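\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\def\eps{\varepsilon}
\def\bfh{{\mathbf h}}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Triple correlations of polynomial sequences]{The triple correlation of polynomial sequences modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integral polynomial of degree $d$ taking distinct values at the natural numbers. When $d\ge 4$, we prove that the triple correlation of $\alpha f(n)$ modulo one is Poissonian in mean square, with a power saving, and also for almost every $\alpha$. The mean square conclusion is false when $d\le 3$. The same results hold for the $m$-level correlation when $d\ge 4m-3$. Previous work, for $f(n)=n^d$, required $d>(2m)^{4m}$.
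\end{abstract}

\maketitle

\section{Introduction}
In this paper we determine the degrees in which the mean square theorem of Rudnick and Sarnak for pair correlations extends to triple correlations. Throughout, $f\in\mathbb Z[x]$ is a polynomial of degree $d\ge 2$ taking distinct values at the natural numbers. The last condition is met by $x^d$, and by any polynomial after a translation. When $m\ge 2$ and $\phi:\mathbb R^{m-1}\to\mathbb R$ has compact support, define
\begin{equation}\label{1.1}
R_m(\alpha;N,\phi)=\frac1N\sum_{y,\mathbf x}\ \sum_{\mathbf l\in\mathbb Z^{m-1}}
\phi\Bigl( \bigl(N(\alpha f(x_i)-\alpha f(y)+l_i)\bigr)_{1\le i<m}\Bigr),
\end{equation}
where $y,x_1,\ldots,x_{m-1}$ run over distinct integers in $[1,N]$. The sequence $\alpha f(n)$ has \emph{Poissonian $m$-level correlation} if $R_m(\alpha;N,\phi)\to\int\phi$ as $N\to\infty$, for every continuous $\phi$ of compact support. We also write
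\[
V_m(N;\phi)=\int_0^1\Bigl|R_m(\alpha;N,\phi)-\int\phi\,\Bigr|^2\d\alpha .
\]

\begin{theorem}\label{theorem1.1}
Suppose that $d\ge 4$. Then there is a number $\delta>0$ such that, for every smooth $\phi$ of compact support,
\[
V_3(N;\phi)\ll N^{-\delta}.
\]
Moreover, for almost every $\alpha$, the sequence $\alpha f(n)$ has Poissonian triple correlation.
\end{theorem}

The condition on $d$ in the first assertion cannot be relaxed. Suppose that $\phi\ge 0$ and $\phi(\mathbf 0)>0$. When $0\le\alpha\le cN^{-d-1}$, with $c>0$ small, every tuple $(y,\mathbf x)$ contributes $\gg N^{-1}$ to \eqref{1.1}, and so $R_m(\alpha;N,\phi)\gg N^{m-1}$. Hence
\begin{equation}\label{1.2}
V_m(N;\phi)\gg N^{2m-3-d}.
\end{equation}
This is the type of obstruction noticed by Rudnick and Sarnak \cite[\S4]{RS1998} (see also \cite[Appendix C]{TW2022}). Thus the triple correlation tends to its Poissonian limit in mean square if and only if $d\ge 4$.

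For correlations of higher order, we come within a factor of about $2$ of the limit $d\ge 2m-2$ imposed by \eqref{1.2}.

\begin{theorem}\label{theorem1.2}
Suppose that $m\ge 2$ and $d\ge 4m-3$. Then there is a number $\delta>0$ such that $V_m(N;\phi)\ll N^{-\delta}$ for every smooth $\phi$ of compact support. Moreover, for almost every $\alpha$, the sequence $\alpha f(n)$ has Poissonian $m$-level correlation.
\end{theorem}

It is expected that for $d\ge 2$ and almost every $\alpha$, all the local statistics of $\alpha n^d$ modulo one are Poissonian (see \cite{RS1998,RSZ2001}). Rudnick and Sarnak \cite{RS1998} proved this for the pair correlation in 1998. Correlations of all orders are known for almost all dilates of lacunary sequences \cite{RZ2002}, but polynomials have been harder to treat. Technau and Walker \cite{TW2022} obtained the triple correlation of $\alpha n^2$ at scales exceeding the mean spacing by a factor $N^{1/4+\eps}$. The closest earlier result is due to Lutsko, Rome and Technau \cite{LRT2026}, who showed that $\alpha n^d$ has Poissonian $m$-level correlation for almost every $\alpha$ when $d>(2m)^{4m}$. For the triple correlation, their condition is $d>6^{12}$.

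The mean square $V_m$ is controlled by the number of linear relations, with coefficients of size about $N$, between $2m$ values of $f$. In \cite{LRT2026} the coefficients are fixed, and points are counted on the resulting diagonal hypersurface. We instead fix all but one of the arguments of $f$, and count the values of the last argument for which some relation exists. Our tool is the determinant method of Bombieri and Pila \cite{BP1989}, in the $p$-adic form of Heath-Brown \cite{HB2002} and Salberger \cite{Sal2023}. This method ordinarily lowers the dimension of a variety one step at a time, at a cost for each step. The recent preprint \cite{OAI2026} manages these successive steps using many small auxiliary primes and a deletion argument. We also use many small primes and delete some of them, but with a different aim. We find a single residue class, to a modulus almost as large as the set being counted, that satisfies no more polynomial equations than a large part of that set. One determinant then suffices.

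The lemma on residue classes is proved in \S2, and the determinant estimates in \S3. In \S4 we reduce both theorems to a counting problem for lattices. This problem is solved for $m=3$ in \S5, and for general $m$ in \S6. We close in \S7 with comments on prime arguments and on the degrees that we do not reach.

We write $e(z)={\rm e}^{2\pi{\rm i}z}$, and $|\mathbf h|$ denotes Euclidean length. The integer $N$ is always large. Unless $\eps$ has been fixed, an estimate involving it holds for every $\eps>0$. The letter $\delta$ denotes a positive number depending at most on $d$ and $m$, which may change from line to line. Implicit constants may depend on $f$, $m$, $\phi$, $\eps$ and on parameters described as fixed. They never depend on the integers $a_i$ of \S3.

\section{An auxiliary lemma on residue classes}
We use the Loomis--Whitney inequality \cite{LW1949}. Let $\Omega$ be a subset of a product of $j\ge 2$ finite sets, let $\pi_i$ be the projection omitting the $i$-th coordinate, and let $\mu$ denote density in the relevant product. Then
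\begin{equation}\label{2.1}
\mu(\Omega)^{1-1/j}\le\prod_i\mu(\pi_i\Omega)^{1/j}\le\frac1j\sum_i\mu(\pi_i\Omega).
\end{equation}

\begin{lemma}\label{lemma2.1}
Fix $\eps>0$ and $K,C\in\mathbb N$. Let $\mathscr S$ be a set of at least $N^{2\eps}$ integers in $[1,N]$, and let $\mathbf v:\mathscr S\to\mathbb Q^K$ be any map. Then there is a set $\mathscr T\subseteq\mathscr S$, with $|\mathscr T|\ge N^{-\eps}|\mathscr S|$, having the following property. For each non-zero $G\in\mathbb Z[x]$ of degree at most $C$, with coefficients at most $N^C$ in modulus, there is a squarefree integer $q\ge N^{-2\eps}|\mathscr S|$ and an integer $a$ with $(G(a),q)=1$ such that
\[
{\rm span}\{\mathbf v(n):n\in\mathscr T,\ n\equiv a\ ({\rm mod}\ q)\}={\rm span}\,\mathbf v(\mathscr T).
\]
\end{lemma}

\begin{proof}
Put $\theta=N^{-\eps/K}$. Starting from $\mathscr S$, pass to a subset of relative density at least $\theta$ whose image has smaller span, for as long as this is possible. After at most $K$ steps we reach a set $\mathscr T$, of cardinality $M\ge N^{-\eps}|\mathscr S|$, that has no such subset.

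Now let $G$ be given. Fix an integer $J\ge K+2$ with $K/J<\eps$, and put $P=M^{1/J}$ and $Q=(\log N)^{J+1}$. Choose distinct primes $p_1,\ldots,p_J$ in $(P/2,P]$ uniformly at random. When $I\subseteq\{1,\ldots,J\}$ and $n\in\mathscr T$, write
\[
q_I=\prod_{i\in I}p_i\quad\text{and}\quad \mathscr T_I(n)=\{n'\in\mathscr T:n'\equiv n\ ({\rm mod}\ q_I)\}.
\]
Since $P\ge N^{\eps/J}$, a non-zero integer of size $N^{O(1)}$ has $O(1)$ prime factors exceeding $P/2$. The expected size of $\mathscr T_I(n)$ is therefore
\[
\ll 1+M(P^{-1}\log N)^{|I|}\ll M(\log N)^JP^{-|I|}.
\]
Likewise, when $G(n)\ne 0$, the probability that some $p_i$ divides $G(n)$ is $o(1)$. By Markov's inequality, we may thus fix the primes so that at least half of the elements $n$ of $\mathscr T$ satisfy
\begin{equation}\label{2.2}
|\mathscr T_I(n)|\le QM/q_I\quad\text{and}\quad (G(n),q_I)=1\quad\text{for all $I$}.
\end{equation}

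Let $U_I(n)$ be the span of $\mathbf v(\mathscr T_I(n))$. Given $n$, start with $I=\{1,\ldots,J\}$, and delete an index from $I$ whenever doing so enlarges $U_I(n)$. This process stops after at most $K$ deletions. By the pigeonhole principle, there is a set $I$ of cardinality $j\ge J-K$, and a set $\mathscr T^*$ of at least $2^{-J-1}M$ elements satisfying \eqref{2.2}, such that
\begin{equation}\label{2.3}
U_I(n)=U_{I\setminus\{i\}}(n)\quad (n\in\mathscr T^*,\ i\in I).
\end{equation}

For each subspace $U$, let $w_UM$ be the number of $n\in\mathscr T^*$ with $U_I(n)=U$, and let $\Omega_U$ be the image of these elements in $\prod_{i\in I}\mathbb Z/p_i\mathbb Z$. By \eqref{2.2} one has $w_U\le Q\mu(\Omega_U)$. By \eqref{2.3}, for each $i\in I$ the sets $\pi_i\Omega_U$ are pairwise disjoint as $U$ varies. Hence \eqref{2.1} gives $\sum_U\mu(\Omega_U)^{1-1/j}\le 1$, and so
\[
2^{-J-1}\le\sum_Uw_U\le Q\max_Uw_U^{1/j}.
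\]
It follows that $w_U\ge(2^{J+1}Q)^{-J}>\theta$ for some $U$. Since $\mathbf v(n)\in U_I(n)$, our choice of $\mathscr T$ forces this $U$ to be the span of $\mathbf v(\mathscr T)$. We take $q=q_I$, and for $a$ we take any element of $\mathscr T^*$ with $U_I(a)=U$. Finally, one has $q\gg M^{1-K/J}$, whence $q\ge N^{-\eps}M\ge N^{-2\eps}|\mathscr S|$.
\end{proof}

\section{Polynomial values and ratios of linear forms}
In this section $k\in\mathbb N$ is fixed, $a_1,\ldots,a_k$ are arbitrary integers, and $B_1,\ldots,B_k\ge 1$. Put
\[
\ell(\bfh)=a_1h_1+\ldots+a_kh_k\quad\text{and}\quad F(x,\bfh)=h_kf(x)-\ell(\bfh).
\]
Let $\mathscr S$ be a set of integers $n\in[1,N]$, for each of which we are given a vector $\bfh(n)\in\mathbb Z^k$ with
\[
F(n,\bfh(n))=0,\quad h_k(n)\ne 0\quad\text{and}\quad |h_i(n)|\le B_i\quad (1\le i\le k).
\]
We seek upper bounds for $|\mathscr S|$.

Denote by $\mathscr M(u,b)$ the module of polynomials in $\mathbb Z[x,\bfh]$ that have degree less than $u$ in $x$ and are homogeneous of degree $b$ in $\bfh$. Evaluation at $(n,\bfh(n))$ turns each such polynomial into a function on $\mathscr S$. Once a subset $\mathscr T$ has been specified, we write $r(u,b)$ for the rank of the module of functions on $\mathscr T$ arising from $\mathscr M(u,b)$.

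\begin{lemma}\label{lemma3.1}
Fix $\eps>0$ and integers $E\ge d$ and $D\ge 1$. Suppose that $|\mathscr S|\ge N^{2\eps}$ and that $B_i\le N^d$ for all $i$. Then there is a set $\mathscr T\subseteq\mathscr S$ with $|\mathscr T|\ge N^{-\eps}|\mathscr S|$, and there are $\rho=r(E,D)$ points of $\mathscr T$, such that evaluation at these points maps $\mathscr M(E,D)$ onto a lattice $\Gamma\subseteq\mathbb Z^\rho$ of rank $\rho$ with
\[
\det\Gamma\ge\bigl(N^{-2\eps}|\mathscr S|\bigr)^\nu,\quad\text{where}\quad
\nu=\sum_{u=d}^{E-1}r(u,D)+d\sum_{b=0}^{D-1}r(d,b).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma2.1}, with $\mathbf v(n)$ the vector of values of the monomials in $\mathscr M(E,D)$, to obtain $\mathscr T$. For each pair $(u,b)$ with $d\le u\le E$ and $0\le b\le D$, select $r(u,b)$ monomials in $\mathscr M(u,b)$, and equally many points of $\mathscr T$, so that the determinant of values is non-zero. Let $G(x)$ be the product of all these determinants, the leading coefficient of $f$, and the factors $h_k(n)(x-n)$ for all the selected points $n$. Then $G$ has degree $O(1)$ and coefficients of size $N^{O(1)}$. Take $q$ and $a$ as in Lemma \ref{lemma2.1}, and choose $\rho$ points of $\mathscr T$ congruent to $a$ modulo $q$ at which the vectors $\mathbf v(n)$ are independent. Evaluation at these points identifies the module of functions on $\mathscr T$ arising from $\mathscr M(E,D)$ with a lattice $\Gamma\subseteq\mathbb Z^\rho$ of rank $\rho$.

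Let $p$ be a prime dividing $q$, and suppose that $1\le j\le E-d+dD$. If $j\le E-d$, put $u=E-j$ and $c=0$. Otherwise put $u=d$ and $c=\lceil(j-E+d)/d\rceil$. In both cases $u+j\le E+cd$ and $0\le c\le D$. Consider the polynomials
\begin{equation}\label{3.1}
(x-a)^jh_k^c\,g(x,\bfh),
\end{equation}
where $g$ runs over the selected monomials of $\mathscr M(u,D-c)$. By repeated division by $f$, every element of $\mathbb Z_p[x]$ of degree less than $E+cd$ has the shape $\sum_{i=0}^cg_if^i$, with $g_i\in\mathbb Z_p[x]$ of degree less than $E$. On $\mathscr S$ one has $h_k^cf^i=h_k^{c-i}\ell^i$. Thus the functions \eqref{3.1} belong to $\Gamma_p=\Gamma\otimes\mathbb Z_p$, and they plainly lie in $p^j\mathbb Z_p^\rho$. Since $p\nmid G(a)$, their determinant at the points selected for $(u,D-c)$ is a $p$-adic unit. They are therefore independent in $\Gamma_p/p\Gamma_p$.

The image of $\Gamma_p\cap p^j\mathbb Z_p^\rho$ in $\Gamma_p/p\Gamma_p$ has dimension equal to the number of elementary divisors of $\Gamma$ divisible by $p^j$. This number is consequently at least $r(u,D-c)$. Summing over $j$ shows that $p^\nu\mid\det\Gamma$, and hence $q^\nu\mid\det\Gamma$.
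\end{proof}

\begin{lemma}\label{lemma3.2}
One has $|\mathscr S|\ll N^\eps(B_1\cdots B_k)^{1/d}$. Suppose in addition that $k\ge 2$, that every $B_i$ is equal to $B$, and that the vectors $\bfh(n)$ are all zeros of a non-zero rational form of fixed degree $D_0$. Then $|\mathscr S|\ll N^\eps B^{(k-1)/d}$.
\end{lemma}

\begin{proof}
We may assume the hypotheses of Lemma \ref{lemma3.1}, since otherwise both bounds are trivial. Apply that lemma with $E=d$ and $D$ large. Then $\nu=d\Sigma$, where $\Sigma=\sum_{b<D}r(d,b)$. Choose $\rho$ monomials of $\mathscr M(d,D)$ that are independent on $\mathscr T$, and let $\Sigma_i$ be the sum of the exponents of $h_i$ in them. Those divisible by $h_i^c$ remain independent after division by $h_i^c$, so they number at most $r(d,D-c)$. Summing over $c\ge 1$ gives $\Sigma_i\le\Sigma$. In particular, one has $D\rho=\sum_i\Sigma_i\le k\Sigma$. The chosen monomials generate a sublattice of $\Gamma$ of full rank, and so
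\begin{equation}\label{3.2}
\bigl(N^{-2\eps}|\mathscr S|\bigr)^{d\Sigma}\le\det\Gamma\ll N^{d\rho}B_1^{\Sigma_1}\cdots B_k^{\Sigma_k}.
\end{equation}
Hence $|\mathscr S|\ll N^{2\eps+k/D}(B_1\cdots B_k)^{1/d}$, which proves the first assertion.

For the second, make an invertible rational linear change of the variables $\bfh$ so that the given form contains the term $h_1^{D_0}$. The functions arising from $\mathscr M(d,D)\otimes\mathbb Q$ then have a basis of monomials in the new variables in which $h_1$ has exponent less than $D_0$. The counting argument above, applied to this basis, yields
\[
D\rho\le D_0\rho+(k-1)\Sigma\le(k-1+kD_0/D)\Sigma .
\]
The right hand side of \eqref{3.2} is now $N^{d\rho}B^{D\rho}$, and $B\le N^d$. We conclude that $|\mathscr S|\ll N^{2\eps+k(D_0+1)/D}B^{(k-1)/d}$.
\end{proof}

When $d=4$, the first bound of Lemma \ref{lemma3.2} just fails to give Theorem \ref{theorem1.1}. We obtain a further small saving by taking $E$ proportional to $D$ and using the size of the coefficients of $F$. The principle that large coefficients assist the determinant method appears in work of Ellenberg and Venkatesh \cite{EV2005} and Walsh \cite{Wal2015}.

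\begin{lemma}\label{lemma3.3}
Suppose that $d\ge 4$ and $k\in\{3,4\}$, that every $B_i$ is equal to $B\ge N^{1/25}$, and that $|a_1|\ge N^{d-1/100}$. Then $|\mathscr S|\ll B^{k/4}N^{-\delta}$.
\end{lemma}

\begin{proof}
For $d\ge 5$ this follows from Lemma \ref{lemma3.2}, so suppose that $d=4$. Fix a small $\eps>0$. We may assume that $B\le N^2$ and $|\mathscr S|\ge N^{2\eps}$. Put $\xi=1/100$, fix a large multiple $w$ of $100$, and apply Lemma \ref{lemma3.1} with
\[
E=\xi w\quad\text{and}\quad D=(k-1)w/4.
\]

The polynomial $F$ is irreducible over $\mathbb Q$, being linear in $h_1$ with coefficient $-a_1\ne 0$. Suppose that some $g\in\mathscr M(E,D)$ not divisible by $F$ vanishes on $\mathscr T$. The resultant of $F$ and $g$ with respect to $x$ is then a non-zero form in $\bfh$, of degree $O(1)$, that vanishes at $\bfh(n)$ for every $n\in\mathscr T$. The second part of Lemma \ref{lemma3.2}, applied to $\mathscr T$, gives $|\mathscr S|\ll N^{2\eps}B^{(k-1)/4}$, and this suffices.

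We may therefore suppose that only multiples of $F$ in $\mathscr M(E,D)$ vanish on $\mathscr T$. On multiplying by $h_k^{D-b}$, we see that the same holds in $\mathscr M(u,b)$ for $4\le u\le E$ and $0\le b\le D$. Write $\omega_b=\binom{b+k-1}{k-1}$ and $\omega=\omega_D-\omega_{D-1}$, so that $4\omega_{D-1}=\omega w$. Then
\[
r(4,b)=4\omega_b\quad\text{and}\quad r(u,D)=u\omega_D-(u-4)\omega_{D-1}=\omega(u+w).
\]
Since $\sum_{b<D}\omega_b=\omega_{D-1}(D+k-1)/k$, it follows that
\begin{equation}\label{3.3}
\nu=\omega w^2\bigl(\kappa+O(1/w)\bigr),\quad\text{where}\quad \kappa=\tfrac12\xi^2+\xi+(k-1)/k.
\end{equation}
Here and below, the constants in the terms $O(1/w)$ are absolute.

To estimate $\det\Gamma$, equip $\mathbb R[x,\bfh]$ with the Euclidean norm for which the monomials in $x/N$ and $h_i/B$ are orthonormal. In this norm
\[
\det\mathscr M(u,b)=N^{\omega_bu(u-1)/2}B^{bu\omega_b},
\]
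and the evaluation map on $\mathscr M(E,D)\otimes\mathbb R$ has operator norm $O(1)$. Let $F_0$ be $F$ divided by its content, which divides the leading coefficient of $f$. By Gauss's lemma, the kernel of evaluation on $\mathscr M(E,D)$ is $F_0\mathscr M(E-4,D-1)$, of rank $K=(E-4)\omega_{D-1}$. By compactness, for polynomials $g$ of bounded degree one has $\|F_0g\|\gg\|F_0\|\,\|g\|\gg|a_1|B\|g\|$. Thus
\[
\det\Gamma\ll\frac{\det\mathscr M(E,D)}{(|a_1|B)^K\det\mathscr M(E-4,D-1)}\le B^{D\rho}N^\eta,
\]
where $D\rho=\tfrac14\omega w^2(k-1)(1+\xi)$ and
\[
\eta=\omega_D\binom E2-\omega_{D-1}\binom{E-4}2-(4-\xi)K=\omega w^2\bigl(\tfrac34\xi^2+O(1/w)\bigr).
\]

Define $\gamma$ and $\sigma$ by $B^{1/4}=N^\gamma$ and $N^{-2\eps}|\mathscr S|=N^{k\gamma+\sigma}$, and note that $\gamma\ge\xi$. On comparing our two bounds for $\det\Gamma$ and using \eqref{3.3}, we find that when $N$ is large,
\[
(k\gamma+\sigma)\kappa\le(k-1)(1+\xi)\gamma+\tfrac34\xi^2+O(1/w).
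\]
Hence $\sigma\kappa\le-\gamma\xi+\tfrac34\xi^2+O(1/w)\le-\tfrac14\xi^2+O(1/w)$. Since $0<\kappa<1$, we obtain $\sigma\le-\xi^2/5$ when $w$ is large enough. The lemma follows on taking $\eps=\xi^2/20$.
\end{proof}

\section{The passage to lattices of relations}
From now on we write $t=2m-2$. By a \emph{tuple} we mean a choice of integers $y,y',x_1,\ldots,x_t$ in $[1,N]$ such that $y,x_1,\ldots,x_{m-1}$ are distinct and $y',x_m,\ldots,x_t$ are distinct. Put $y_i=y$ for $i<m$ and $y_i=y'$ for $i\ge m$, and define
\[
A_i=f(x_i)-f(y_i)\quad\text{and}\quad L_j=\{\bfh\in\mathbb Z^j:h_1A_1+\ldots+h_jA_j=0\}.
\]
The integers $A_i$ are non-zero. We regard $L_{j-1}$ as the sublattice of $L_j$ on which $h_j=0$. When $1\le s<t$ and $Y\ge 1$, let $T_s(Y)$ be the number of tuples for which $L_t$ has a sublattice of rank $s$ and determinant at most $Y$. Our objective is the estimate
\begin{equation}\label{4.1}
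T_s(Y)\ll YN^{2m-s-\delta}\quad(1\le s<t,\ Y\ge 1).
\end{equation}

We use two standard facts from the geometry of numbers (see \cite{Cas1959}). First, a lattice with successive minima $\mu_i$ has determinant $\asymp\prod\mu_i$, and it has a \emph{reduced basis} $(\mathbf b_i)$, for which $|\mathbf b_i|\asymp\mu_i$ and $|\sum z_i\mathbf b_i|\gg\max|z_i|\mu_i$. Second, if $\Lambda\subseteq L_j$ is not contained in $L_{j-1}$, and $\Lambda_0=\Lambda\cap L_{j-1}$, then $\Lambda=\Lambda_0+\mathbb Z\bfh$ for a vector $\bfh$ with $h_j\ne 0$, and
\begin{equation}\label{4.2}
\det\Lambda/\det\Lambda_0={\rm dist}(\bfh,\mathbb R\Lambda_0)\ge 1.
\end{equation}
The zero lattice is given determinant $1$.

\begin{lemma}\label{lemma4.1}
Let $y,y',x_1,\ldots,x_{j-1}$ be given, together with a sublattice $\Lambda_0\subseteq L_{j-1}$ and a number $Z\ge 1$. Then the number of $x_j$ for which $L_j$ contains a vector $\bfh$ with $h_j\ne 0$ and ${\rm dist}(\bfh,\mathbb R\Lambda_0)\le Z$ is
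\[
\ll N^\eps\bigl(Z^{j-\rk\Lambda_0}\det\Lambda_0\bigr)^{1/d}.
\]
\end{lemma}

\begin{proof}
Put $k=j-\rk\Lambda_0$. Project $\mathbb Z^{j-1}$ onto the orthogonal complement of $\Lambda_0$. The image is a lattice of rank $k-1$ and determinant at least $1/\det\Lambda_0$. It is generated by vectors of length at most $1$, so its successive minima $\mu_i$ are at most $1$. The linear form $h_1A_1+\ldots+h_{j-1}A_{j-1}$ factors through this projection, and is therefore an integral linear form in the coordinates $z_1,\ldots,z_{k-1}$ with respect to a reduced basis. For the vectors $\bfh$ in question one has $z_i\ll Z/\mu_i$ and $1\le|h_j|\le Z$, and $h_jf(x_j)$ is equal to an integral linear form in $z_1,\ldots,z_{k-1},h_j$ that does not depend on $x_j$. The conclusion now follows from Lemma \ref{lemma3.2}.
\end{proof}

\begin{lemma}\label{lemma4.2}
The estimate \eqref{4.1} holds when $Y\le N^{1/(4t)}$ and when $Y\ge N^t$.
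\end{lemma}

\begin{proof}
The second range is trivial. In the first, counting reduced bases shows that $\mathbb Z^t$ has $O(Y^{t+\eps})$ sublattices $\Lambda$ of rank $s$ and determinant at most $Y$. Consider one of these. The condition $\Lambda\subseteq L_t$ expresses $s$ of the $A_i$ as prescribed rational combinations of the other $t-s$. The last $s-1$ of these equations determine $s-1$ of the $x_i$ in terms of the remaining $2m-s+1$ variables. The first is a non-trivial linear equation between the values of $f$ at those variables, and its coefficients sum to zero on each of the two groups of distinct variables. If it has only two non-zero coefficients, then it has no solution. Otherwise, by orthogonality and H\"older's inequality, its solutions number at most
\[
N^{2m-s-2}\int_0^1\Bigl|\sum_{1\le x\le N}e(\alpha f(x))\Bigr|^3\d\alpha\ll N^{2m-s-1/2+\eps}.
\]
Here we used the bound $O(N^{2+\eps})$ for the fourth moment of this sum, which follows from the divisor estimate since $x-y$ divides $f(x)-f(y)$. Thus $T_s(Y)\ll N^{2m-s-1/4+\eps}$.
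\end{proof}

\begin{lemma}\label{lemma4.3}
Suppose that \eqref{4.1} holds. Then $V_m(N;\phi)\ll N^{-\delta}$ for every smooth $\phi$ of compact support, and $\alpha f(n)$ has Poissonian $m$-level correlation for almost every $\alpha$.
\end{lemma}

\begin{proof}
The reduction follows the usual pattern (see \cite{RS1998,TY2023}). By Poisson summation,
\[
R_m(\alpha;N,\phi)=N^{-m}\sum_{\bfh\in\mathbb Z^{m-1}}\widehat\phi(\bfh/N)\sum_{y,\mathbf x}e\bigl(\alpha(h_1A_1+\ldots+h_{m-1}A_{m-1})\bigr).
\]
Put $H=N^{1+\eps}$. The term $\bfh=\mathbf 0$ is $\int\phi+O(1/N)$, and the terms with $|\bfh|>H/2$ contribute $O(1/N)$. By orthogonality, therefore,
\[
V_m(N;\phi)\ll N^{-2}+N^{-2m}\sum_{\text{tuples}}\#\{\bfh\in L_t:0<|\bfh|\le H\}.
\]
Suppose that exactly $s$ of the successive minima $\mu_i$ of $L_t$ are at most $H$. The summand vanishes if $s=0$. Otherwise it is $O(H^s/(\mu_1\cdots\mu_s))$, and the tuple is counted by $T_s(\mu_1\cdots\mu_s)$. A dyadic dissection and \eqref{4.1} give the bound claimed for $V_m$.

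Take $N_i=i^C$, with $C$ a large integer. Then $\sum_iV_m(N_i;\phi)$ converges. For almost every $\alpha$, it follows that $R_m(\alpha;N_i,\phi)\to\int\phi$ for all $\phi$ in any prescribed countable family of smooth functions. Let $\mathfrak B$ be a box with rational vertices. Choose smooth functions $\phi^\pm$ of compact support with values in $[0,1]$, such that $\phi^-$ is supported in the interior of $\mathfrak B$ and $\phi^+=1$ on a neighbourhood of its closure. Since $N_{i+1}/N_i\to 1$, for large $i$ and $N_i\le N\le N_{i+1}$ one has
\[
N_iR_m(\alpha;N_i,\phi^-)\le NR_m(\alpha;N,1_{\mathfrak B})\le N_{i+1}R_m(\alpha;N_{i+1},\phi^+).
\]
Letting $\int(\phi^+-\phi^-)$ tend to zero through a sequence, we find that for almost every $\alpha$ one has $R_m(\alpha;N,1_{\mathfrak B})\to{\rm vol}\,\mathfrak B$ for all such boxes. Approximation by step functions completes the proof.
\end{proof}

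\section{The triple correlation}
In this section $m=3$, $t=4$ and $d\ge 4$. When $j\in\{3,4\}$ and $W\ge 1$, let $S_j(W)$ be the number of choices of $y,y',x_1,\ldots,x_j$ for which $L_j$ contains a non-zero vector of length at most $W$.

\begin{lemma}\label{lemma5.1}
One has $S_j(W)\ll N^{j+1+\eps}W^{j/4}$. When $W\ge N^{1/25}$, moreover, one has $S_j(W)\ll N^{j+1-\delta}W^{j/4}$.
\end{lemma}

\begin{proof}
Let $h_i$ be the last non-zero coordinate of the vector in question. Given the other $j+1$ variables, Lemma \ref{lemma3.2} leaves $O(N^\eps W^{i/4})$ choices for $x_i$. This proves the first assertion, and it also gives an acceptable contribution to the second when $i<j$. When $i=j$ and $|A_1|\ge N^{d-1/100}$, we apply Lemma \ref{lemma3.3} instead. Finally, if $|A_1|<N^{d-1/100}$, then $x_1$ lies within $N^{1-1/(100d)}$ of a complex root of $f(x)-f(y)$. There are then only $O(N^{j+1-1/(100d)})$ choices for the variables other than $x_j$, and Lemma \ref{lemma3.2} again suffices.
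\end{proof}

\begin{lemma}\label{lemma5.2}
For all $Y\ge 1$ one has $T_3(Y)\ll N^{3+\eps}Y^{3/4}$.
\end{lemma}

\begin{proof}
The lattice $L_4$ has rank $3$ and determinant $|\mathbf A|/g$, where $g$ is the greatest common divisor of the $A_i$. Thus, for the tuples being counted, one has $f(x_i)=f(y_i)+gz_i$ with $|z_i|\le Y$. There are $O(N^{3+\eps})$ choices for $y,y',x_1$ and the divisor $g$ of $A_1$. Lemma \ref{lemma3.2}, with $k=2$, $B_1=Y$ and $B_2=1$, then leaves $O(N^\eps Y^{1/4})$ choices for each of $x_2,x_3,x_4$.
\end{proof}

\begin{lemma}\label{lemma5.3}
When $N^{1/16}\le Y\le N^4$, one has $T_2(Y)\ll YN^{4-\delta}$.
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq L_4$ have rank $2$ and determinant at most $Y$. We may suppose that $\Lambda$ is primitive. The symmetries of the set of tuples permute the four coordinates transitively, so we may also suppose that $\Lambda\not\subseteq L_3$. Then $\Lambda\cap L_3=\mathbb Z\mathbf w$ for a primitive vector $\mathbf w$, and $|\mathbf w|\le Y$ by \eqref{4.2}.

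Suppose first that $\mathbf w$ is a shortest non-zero vector of $L_3$, and that $W/2<|\mathbf w|\le W$, where $W\le 2Y$ is a power of $2$. There are at most $S_3(W)$ choices for $y,y',x_1,x_2,x_3$, and each leaves $O(1)$ choices for $\mathbf w$. By \eqref{4.2} and Lemma \ref{lemma4.1}, with $Z=Y/|\mathbf w|$, there are then $O(N^\eps(Y^3W^{-2})^{1/4})$ choices for $x_4$. By Lemma \ref{lemma5.1}, the resulting contribution is
\[
\ll N^{4-\delta}Y^{3/4}W^{1/4}\quad\text{when $W\ge N^{1/25}$},
\]
and is $O(N^{4+1/100+\eps}Y^{3/4})$ otherwise. Since $Y^{1/4}\ge N^{1/64}$, both bounds are acceptable after summation over $W$.

In the remaining case, $L_3$ contains a non-zero vector $\mathbf w'$ shorter than $\mathbf w$. It is not proportional to $\mathbf w$, so $\Lambda+\mathbb Z\mathbf w'$ has rank $3$ and determinant at most $Y^2$. By Lemma \ref{lemma5.2}, the number $T$ of such tuples satisfies
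\begin{equation}\label{5.1}
T\le T_3(Y^2)\ll N^{3+\eps}Y^{3/2}.
\end{equation}
This suffices when $Y\le N$. When $Y>N$, we use also the fact that $\Lambda$ contains a non-zero vector of length at most $2Y^{1/2}$, by Minkowski's theorem. Lemma \ref{lemma5.1} then gives
\begin{equation}\label{5.2}
T\le S_4(2Y^{1/2})\ll N^{5-\delta}Y^{1/2}.
\end{equation}
The geometric mean of \eqref{5.1} and \eqref{5.2} is a bound of the required shape.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.1}]
By Lemmas \ref{lemma4.2} and \ref{lemma4.3}, it suffices to verify \eqref{4.1} for $N^{1/16}\le Y\le N^4$. Since $T_1(Y)=S_4(Y)$, the case $s=1$ is given by Lemma \ref{lemma5.1}. The cases $s=2$ and $s=3$ follow from Lemmas \ref{lemma5.3} and \ref{lemma5.2}, respectively.
\end{proof}

\section{Correlations of higher order}
We now suppose that $d\ge 4m-3$, so that $d>2t$. We again choose the variables one at a time. To apply Lemma \ref{lemma4.1} efficiently, we need sublattices of $L_{j-1}$ that are determined by the variables already chosen. These come from the canonical filtration of Stuhler \cite{Stu1976} and Grayson \cite{Gra1984}, which rests on the inequality
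\begin{equation}\label{6.1}
\det(\Lambda+\Lambda')\det(\Lambda\cap\Lambda')\le\det\Lambda\,\det\Lambda',
\end{equation}
valid for any two sublattices of a Euclidean lattice.

When $\lambda>0$, put $\Phi_\lambda(\Lambda)=\log_N\det\Lambda-\lambda\rk\Lambda$. By \eqref{6.1}, the sum of two sublattices of $L_j$ minimising $\Phi_\lambda$ also minimises it. Hence there is a largest minimiser $\Lambda_j(\lambda)$, and it is primitive. A further application of \eqref{6.1} gives
\[
\Phi_\lambda\bigl(\Lambda_j(\lambda)+\Lambda_{j-1}(\lambda)\bigr)\le\Phi_\lambda(\Lambda_j(\lambda)),
\]
because $\Lambda_j(\lambda)\cap\Lambda_{j-1}(\lambda)\subseteq L_{j-1}$. Thus $\Lambda_{j-1}(\lambda)\subseteq\Lambda_j(\lambda)$. Two of the lattices $\Lambda_j(\lambda)$ with the same $j$ and the same rank have the same determinant, and hence coincide. In particular, $\Lambda_j(\lambda)$ takes at most $j+1$ values as $\lambda$ varies.

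Define
\[
P_j(\lambda)=j\lambda+\Phi_\lambda(\Lambda_j(\lambda))\quad\text{and}\quad c_j(\lambda)=\log_N\det\Lambda_j(\lambda).
\]
The function $P_j$ is concave and piecewise linear, with right derivative $j-\rk\Lambda_j(\lambda)$. Hence $c_j(\lambda)=P_j(\lambda)-\lambda P_j'(\lambda)$ is non-decreasing. Comparison with the zero lattice shows that $0\le c_j(\lambda)\le j\lambda$. Finally, put
\[
\Psi_j=\frac{2j}dP_j(1)+\frac12\Bigl(1-\frac{2j}d\Bigr)P_j(2)\quad(0\le j\le t),
\]
so that $\Psi_0=0$.

\begin{lemma}\label{lemma6.1}
Suppose that $1\le j\le t$. Then $0\le\Psi_j-\Psi_{j-1}\ll 1$. Moreover, given $y,y',x_1,\ldots,x_{j-1}$ and $\psi\ge 0$, the number of $x_j$ with $\Psi_j-\Psi_{j-1}\le\psi$ is $O(N^{\psi+\eps})$.
\end{lemma}

\begin{proof}
Write
\[
\Delta(\lambda)=P_j(\lambda)-P_{j-1}(\lambda)\quad\text{and}\quad u(\lambda)=\rk\Lambda_j(\lambda)-\rk\Lambda_{j-1}(\lambda).
\]
By \eqref{4.2} and the inclusion $L_{j-1}\subseteq L_j$, one has $0\le\Delta(\lambda)\le\lambda$. The function $u$ is a right-continuous step function, and $\Delta$ has right derivative $1-u$. One has $u(\lambda)=0$ if and only if $\Lambda_j(\lambda)\subseteq L_{j-1}$, and in this case $\Delta(\lambda)=\lambda$. Since $P_{j-1}(\lambda)/\lambda$ has right derivative $-c_{j-1}(\lambda)/\lambda^2$, we have
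\begin{equation}\label{6.2}
\Psi_j-\Psi_{j-1}=\frac{2j}d\Delta(1)+\frac12\Bigl(1-\frac{2j}d\Bigr)\Delta(2)+\frac2d\int_1^2\frac{c_{j-1}(z)}{z^2}\d z.
\end{equation}
All three terms are non-negative and bounded, and this proves the first assertion. We divide the integers $x_j$ to be counted into two classes.

Suppose first that $\Delta(1)=1$. If $u(2)=0$, then \eqref{6.2} gives $\psi\ge 1$, and the desired bound is trivial. Otherwise $\psi\ge 2j/d$ and $\Lambda_j(2)\not\subseteq L_{j-1}$. Every vector in a reduced basis of $\Lambda_j(2)$ has length $O(N^2)$, since deleting it cannot decrease $\Phi_2$. Hence $L_j$ contains a vector of length $O(N^2)$ with $h_j\ne 0$. By Lemma \ref{lemma4.1} with $\Lambda_0=\{\mathbf 0\}$, this happens for $O(N^{2j/d+\eps})$ values of $x_j$, as required.

Suppose next that $\Delta(1)<1$. Since $\Delta(2)\ge 0$, there is a least $\lambda\in[1,2]$ with $u(\lambda)\le 1$, and then
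\begin{equation}\label{6.3}
\Delta(1)\ge\Delta(\lambda)+\lambda-1.
\end{equation}
This excludes $u(\lambda)=0$, and so $u(\lambda)=1$. Put $\Lambda_0=\Lambda_{j-1}(\lambda)$ and $c=c_{j-1}(\lambda)$. Then $\Lambda_j(\lambda)\cap L_{j-1}=\Lambda_0$, and \eqref{4.2} provides a vector $\bfh\in L_j$ with $h_j\ne 0$ at distance $N^{\Delta(\lambda)}$ from $\mathbb R\Lambda_0$. From \eqref{6.2}, \eqref{6.3} and the bound $c\le j\lambda$, we obtain
\[
d\psi\ge 2j\bigl(\Delta(\lambda)+\lambda-1\bigr)+c(2/\lambda-1)\ge c+j\Delta(\lambda).
\]
The distance of $\bfh$ from $\mathbb R\Lambda_0$ is therefore at most the number $Z$ defined by $Z^j\det\Lambda_0=N^{d\psi}$. There are at most $j$ possibilities for $\Lambda_0$, and they do not depend on $x_j$. For each of them, Lemma \ref{lemma4.1} leaves $O(N^{\psi+\eps})$ values of $x_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.2}]
A tuple counted by $T_s(Y)$ satisfies $P_t(\lambda)\le(t-s)\lambda+\log_NY$, and hence
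\[
\Psi_t\le t-s+(1/2+t/d)\log_NY.
\]
Round each of the increments $\Psi_j-\Psi_{j-1}$ up to a multiple of $\eps$. There are $O(1)$ possible outcomes. For each outcome, choose $y$ and $y'$, and then apply Lemma \ref{lemma6.1} for $j=1,\ldots,t$ in turn. This gives
\[
T_s(Y)\ll N^{2m-s+\eps}Y^{1/2+t/d}.
\]
Since $t/d<1/2$, the estimate \eqref{4.1} follows for $Y\ge N^{1/(4t)}$. Lemmas \ref{lemma4.2} and \ref{lemma4.3} complete the proof.
\end{proof}

\section{Some comments on primes and on the remaining degrees}
The proof of Lemma \ref{lemma4.3} uses only an upper bound, with a power saving, for a number of solutions. Such a bound survives restriction of the variables to a subset. Let $(b_n)$ be a strictly increasing sequence of natural numbers with $b_n\ll n^{1+\eps}$. On applying \eqref{4.1} with $b_N$ in place of $N$, we find that Theorems \ref{theorem1.1} and \ref{theorem1.2} hold also for the sequence $\alpha f(b_n)$. In particular, when $d\ge 4$ and $p$ runs over the primes, the triple correlation of $\alpha p^d$ is Poissonian for almost every $\alpha$.

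Two questions are not answered here. The first concerns the triple correlation for almost every $\alpha$ when $d=2$ or $3$. By \eqref{1.2}, it cannot be reached by estimating $V_3$, and one would have at least to remove the values of $\alpha$ close to rationals of small denominator. The second concerns the range $2m-2\le d\le 4m-4$ when $m\ge 4$. We expect \eqref{4.1} to hold there, so that $V_m(N;\phi)\to 0$ for all smooth $\phi$ precisely when $d\ge 2m-2$. Theorem \ref{theorem1.1} confirms this expectation for $m=3$.

\end{document}
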